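# A Hele-Shaw problem with interior and free boundary oscillation: stochastic homogenization in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a Hele-Shaw flow in $\mathbb R^d$, $d\ge2$, in which the elliptic operator, the source and the free boundary velocity all oscillate on a small scale. The velocity law is nonlinear and need not come from an obstacle problem. For random media with a finite range of dependence, we prove almost sure homogenization, with an algebraic rate for the moving domains. Turanova and Zhang proved homogenization for this type of problem in one dimension. In place of their subadditive quantity we use a concentration estimate for arrival times.

## 1. Introduction

We consider the following problem in $\mathbb R^d$, $d\ge2$:
$$
\begin{cases}-\nabla\cdot\big(A(\varepsilon^{-1}x,\omega)\nabla p_\varepsilon\big)=F(\varepsilon^{-1}x,\omega)&\text{in }\{p_\varepsilon>0\},\\ \partial_tp_\varepsilon=V(\varepsilon^{-1}x,|\nabla p_\varepsilon|,\omega)\,|\nabla p_\varepsilon|&\text{on }\partial\{p_\varepsilon>0\}.\end{cases}\tag{1.1}
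$$
The second line says that $\{p_\varepsilon>0\}$ grows with normal velocity $V$. The model case is $V(y,q)=b(y)q+g(y)$. As $\varepsilon\to0$, one expects convergence to a deterministic problem
$$
\begin{cases}-\nabla\cdot(\bar A\nabla\bar p)=\bar F&\text{in }\{\bar p>0\},\\ \partial_t\bar p=\bar V(\nabla\bar p)\,|\nabla\bar p|&\text{on }\partial\{\bar p>0\}.\end{cases}\tag{1.2}
$$

Turanova and Zhang [TZ1] proved this for the model law when $d=1$. There the front is a point, it obeys an effective ODE, and its arrival times add up along the line. This structure is absent when $d\ge2$. The reduction to an obstacle problem, used by Kim and Mellet [KM] for $V=b(y)q$, is also unavailable once $g>0$.

Požár and Vu [PV] described the stochastic homogenization of such non-variational flows as probably the most important open problem in the area. They noted that neither a subadditive quantity nor a concentration argument was known. We give a concentration argument, valid in every dimension $d\ge2$.

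### 1.1 Assumptions and main results

Fix $\Lambda\ge1$. A *medium* is a triple $\omega=(A,F,V)$ of scalar functions on $\mathbb R^d$, $\mathbb R^d$ and $\mathbb R^d\times[0,\infty)$ such that $V(y,\cdot)$ is nondecreasing and
$$
\begin{gathered}\Lambda^{-1}\le A,F\le\Lambda,\qquad |\nabla A|,|D^2A|,|\nabla F|\le\Lambda,\qquad \Lambda^{-1}(1+q)\le V(y,q)\le\Lambda(1+q),\\ |V(y,q)-V(y',q')|\le\Lambda(1+q)|y-y'|+\Lambda|q-q'|.\end{gathered}
$$
The set $\Sigma$ of media is compact under locally uniform convergence. Let $\mathcal F(U)$ be the $\sigma$-field generated by the restriction of the medium to $y\in U$.

**Assumption 1.1 (The random medium).** $\mathbb P$ is a translation invariant probability measure on $\Sigma$, and $\mathcal F(U),\mathcal F(U')$ are independent whenever $\operatorname{dist}(U,U')\ge1$. Alternatively, $\mathbb P$ is concentrated on one $\mathbb Z^d$-periodic medium.

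As in [TZ1, TZ2], we describe a solution by its positivity sets, which form a *viscosity flow* (Definition 2.1). The *arrival time* of a flow $\Omega$ at $x$ is $\inf\{t:x\in\Omega(t)\}$.

**Theorem 1.2 (Homogenization).** *Let $d\ge2$ and let Assumption 1.1 hold. There exist $\alpha=\alpha(d,\Lambda)>0$, a positive definite matrix $\bar A$, a number $\bar F>0$, a continuous function $\bar V$ on $\mathbb R^d\setminus\{0\}$, and an event $\Sigma_0$ of probability one with the following properties. The function $\bar V$ is nondecreasing along rays, and $\Lambda^{-1}\le\bar V(\xi)\le C(1+|\xi|)$. For $\omega\in\Sigma_0$, every nonempty bounded open set $\mathcal O$, every $T>0$, and all $\varepsilon<\varepsilon_0(\omega,\mathcal O,T)$:*

1. *Problem (1.2) has a flow $\bar\Omega$ on $[0,\infty)$ and (1.1) has a flow $\Omega_\varepsilon$ on $[0,T+1]$, both starting from $\mathcal O$. They are unique, in the sense that two flows with the same data satisfy $\Omega^1(t)\subset\Omega^2(t')$ for $t<t'$.*
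2. *For all $t\in[0,T]$,*
$$\Omega_\varepsilon(t)\subset\bar\Omega(t+\varepsilon^\alpha),\qquad\bar\Omega(t)\subset\Omega_\varepsilon(t+\varepsilon^\alpha).$$
*The Hausdorff distance between $\Omega_\varepsilon(t)$ and $\bar\Omega(t)$ is at most $C(d,\Lambda,\mathcal O,T)\,\varepsilon^{\alpha/2}$.*
3. *For all $t\in(0,T]$ outside a deterministic countable set, $p_\varepsilon(\cdot,t)\to\bar p(\cdot,t)$ in $L^n(\mathbb R^d)$ for every $n<\infty$. The convergence is locally uniform on the set where the arrival time of $\bar\Omega$ differs from $t$.*

**Remark 1.3.** Compared with [TZ1], the theorem treats higher dimensions, allows general velocity laws, and gives a rate. It does not contain the theorem of [TZ1]. That result allows general stationary ergodic media, a slow variable, and the case $g\equiv0$, none of which is treated here. We make no attempt to optimize $\alpha$.

### 1.2 Strategy of proof

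We drive a flat front with slope $q$ in a direction $e$ and record the time $\mathcal T$ it needs to advance a distance $L$. The main task is to show that $\mathcal T$ concentrates. Following Kesten [Ke] and Armstrong, Cardaliaguet and Souganidis [ACS, AC], we reveal the medium in the order in which the front sweeps it.

For Hamilton–Jacobi equations, the resulting martingale has bounded increments because the speed is bounded and the future does not depend on the swept region. Both properties fail for (1.1).

- The speed is unbounded near re-entrant corners and closing holes. We show instead that flows in two different media are comparable after a time change (Lemma 5.2(a)).
- The pressure depends on $A$ throughout the swept region. We show that changing $A$ far behind the front changes the pressure by a factor close to one, however rough the domain is (Lemma 4.3).

All our comparison results come from a single discrete time step (Lemma 3.2), which uses only the behavior of nearly flat fronts. We apply it below the unit scale, at the scale of the martingale steps, and at scale $1/\varepsilon$.

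### 1.3 Literature review

Viscosity solutions of the Hele-Shaw problem were introduced by Kim [K1]. Set-theoretic solutions were studied by Cardaliaguet and Rouy [CR]. Well-posedness with variable coefficients in general dimensions was recently proved in [TZ2].

Periodic homogenization of the boundary velocity, with the Laplacian in the interior, is due to Kim [K2, K3] and, for time-dependent media, to Požár [P]. For random media in dimension $d\ge2$, the results known to us rely on an obstacle formulation; see [KM, GK, PV]. Local geometric motions in media of finite range are treated in [AC, FI].

Besides the martingale method, we borrow the following ideas:

- comparison of two flows through an intermediate set [CR, TZ2];
- linear behavior of the pressure at regular boundary points [CS];
- local comparison principles for Hele-Shaw flows [K2, P];
- the two-scale expansion with a flux corrector [GNO].

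Apart from textbook facts, the only result we use without proof is Theorem 4.1.

### 1.4 Outline

Section 2 introduces flows, and Section 3 proves a local comparison principle. Section 4 treats the interior oscillation. Section 5 contains the concentration estimate and the construction of $\bar V$. Theorem 1.2 is proved in Section 6.

## 2. Viscosity flows

Constants $C,c$ depend only on $d$ and $\Lambda$ unless stated otherwise. The parameter $\lambda>0$ is always below a small constant of this kind. We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $\mathcal L_a=-\nabla\cdot(a\nabla\,\cdot\,)$. Standard elliptic estimates [GT] are used freely.

Given a point $x$ and a unit vector $e$, put $s=(y-x)\cdot e$ and $s_-=\max(-s,0)$. Let $y^\perp$ be the part of $y-x$ orthogonal to $e$.

Until Section 6 we work at unit scale, with one of two kinds of coefficients.

- The pair $a=A$, $V=V(y,|\xi|)$ comes from a medium.
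- The matrix $a$ is constant with eigenvalues in $[\Lambda^{-1},\Lambda]$, and $V=V(\xi)$ has the properties of $\bar V$ listed in Theorem 1.2.

Sources $f$ are always positive, bounded and Lipschitz.

### 2.1 Definition and existence

The *pressure* of a bounded open set $E$ is the solution $p_E\in H_0^1(E)$ of $\mathcal L_ap_E=f$, extended by zero. It is $C^2$ in $E$, increases with $E$, and satisfies $\mathcal L_ap_E\le f$ in $\mathbb R^d$. It is the increasing limit of the pressures of smooth sets $E'\Subset E$, so the maximum principle needs no regularity of $\partial E$.

We consider nondecreasing families $S(t)$ of bounded open sets and write $p(t)=p_{S(t)}$. Points of $S(t)$ are *wet* at time $t$, and other points are *dry*.

A *barrier* is a function $\varphi\in C^2(\overline U\times[t_1,t_2])$, with $U$ bounded and open, such that $\varphi_t\ge0$ and $\nabla\varphi\ne0$ on $\{\varphi=0\}$. It is an *upper* barrier if
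$$\mathcal L_a\varphi\ge f\ \text{ on }\{\varphi>0\},\qquad\varphi_t>V(y,\nabla\varphi)|\nabla\varphi|\ \text{ on }\{\varphi=0\}.$$
It is a *lower* barrier if both inequalities are reversed. Let $\Gamma=(\overline U\times\{t_1\})\cup(\partial U\times[t_1,t_2])$.

**Definition 2.1 (Viscosity flows).**

1. $S$ is a *subflow* if the following holds for each upper barrier. If $\varphi(y,t)>0$ whenever $(y,t)\in\Gamma$ and $y\in\overline{S(t)}$, and $\varphi\ge p$ at the wet points of $\partial U$, then $\varphi>0$ at all wet points of $U\times[t_1,t_2]$.
2. $S$ is a *superflow* if the following holds for each lower barrier. If all points of $\Gamma$ with $\varphi\ge0$ are wet, and $\varphi\le p$ on $\partial U$, then all points with $\varphi>0$ are wet.
3. A *flow* is both a subflow and a superflow.

This is the barrier form of the viscosity definition (compare [CV, P]): if a viscosity solution crossed a barrier, the barrier would serve as a test function at the first contact. The definition applies to (1.1) by rescaling. A subflow remains a subflow if it is stopped at some time, or extended backward in time as a constant.

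**Lemma 2.2 (Elementary speed bounds).**

*(a) Let $S$ be a superflow. If $B_r(x)\subset S(t)$ and $V\ge v$ on $B_{r+vh}(x)$, then $B_{r+vh}(x)\subset S(t+h)$. In particular, $S(t)+B_{h/\Lambda}\subset S(t+h)$.*

*(b) Let $S$ be a subflow, $Q\ge1$, and $r\le1$ (any $r$ if $a$ is constant). Suppose that $B_r(x)$ is dry at time $t$, and that $p(t+h)\le Qr$ and $f\le Q/r$ in $B_{2r}(x)$. Then $B_{r-CQh}(x)$ is dry at time $t+h$, provided $CQh\le r/2$.*

*(c) Let $S$ be a superflow in a medium. If $B_1(x)\subset S(t)$ and $p(t)\ge m$ in $B_{1/2}(x)$, then $B_3(x)\subset S(t+C/m)$.*

*Proof.* Take $x=0$ and a large constant $n$. We use the barriers
$$\nu(R^2-|y|^2),\qquad CQr\big(e^{-nR^2/r^2}-e^{-n|y|^2/r^2}\big),\qquad m\big(e^{-n|y|^2}-e^{-nR^2}\big),$$
where $R=R(t)$ is affine.

In (a), $\nu$ is so small that $\mathcal L_a\varphi\le f$, and $R'<v$. In (b), $U=B_{2r}$ and $R'=-CQ$; here $\mathcal L_a\varphi\ge Q/r$ for $r/3\le|y|\le2r$, and $|\nabla\varphi|\le CQ$. In (c), $U=B_4\setminus\overline{B}_{1/2}$, and $R$ goes from $3/4$ to $3$ with speed $cm$; here $\mathcal L_a\varphi\le0$ and $|\nabla\varphi|\ge cm$. ∎

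By (b), a subflow on a compact time interval is continuous:
$$S(t+h)\subset S(t)+B_{C\sqrt h}\quad\text{for small }h,\tag{2.1}$$
where $C$ depends also on bounds for $p$ and $f$.

**Lemma 2.3 (Perron's method).** *Suppose the subflows with $S(0)=\mathcal O$ are uniformly bounded on compact time intervals. Then their union is a flow.*

*Proof.* The constant family is a subflow, and the union $S$ is a subflow by definition. Let $\varphi$ be a lower barrier satisfying the hypotheses of Definition 2.1(2). Put $J(t)=\{y\in U:\varphi(y,t\wedge t_2)>0\}$ for $t\ge t_1$, and $J(t)=\emptyset$ before. It suffices to show that $S'=S\cup J$ is a subflow. By the maximum principle, its pressure satisfies $p'\ge\varphi$ on $U\times[t_1,t_2]$.

Let $\psi$ be an upper barrier satisfying the hypotheses of Definition 2.1(1) for $S'$. Then $\psi>0$ on $S$. If $\psi\le0$ somewhere on $J$, let $(y_*,t_*)$ be a first point where $\varphi(\cdot,t\wedge t_2)\ge0$ and $\psi\le0$. This point is not wet for $S$, so it lies on neither parabolic boundary. Also $t_*\le t_2$, since $\psi_t\ge0$.

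Before time $t_*$ we have $\varphi\le p'\le\psi$ on $J$. Hence at $(y_*,t_*)$ both functions vanish, $\nabla\psi=k\nabla\varphi$ with $k\ge1$, and $\varphi_t/|\nabla\varphi|\ge\psi_t/|\nabla\psi|$. This contradicts the barrier inequalities and the monotonicity of $V$. ∎

### 2.2 Nearly flat fronts

**Definition 2.4 (Flat tests).** Fix $(x,e,q)$ with $q\ge0$, and a *window* $(\rho,\eta)$.

- $S$ *passes* $\mathrm{Slow}(\ell,\tau)$ if $x\notin S(t+\tau)$ whenever, in $B_\rho(x)$,
$$S(t)\subset\{s<-\ell\},\quad S(t+\tau)\subset\{s<\eta\},\quad p(t+\tau)\le qs_-+\eta,\quad f\le\eta/\rho^2.$$
- $S$ *passes* $\mathrm{Fast}(\ell,\tau)$ if $x\in S(t+\tau)$ whenever, in $B_\rho(x)$,
$$\{s<-\ell\}\subset S(t),\qquad p(t)\ge qs_--\eta.$$

The *coefficients pass* Slow (resp. Fast) if all their subflows (resp. superflows) do, for every source.

Passing Slow at one slope implies passing it at all smaller slopes. By Lemma 2.2(a), $\mathrm{Fast}(\ell,\tau)$ holds at every slope if $\ell\le\rho/4$ and $\ell/\tau<\inf_{B_\rho(x)}V$.

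Let $\eta=\lambda^3\rho$, $q\ge\lambda$, $R_0=\rho/\lambda$ and $|h|\le2\eta$. Define
$$\theta_h^+=|y-x-R_0e|-R_0-h,\qquad\theta_h^-=R_0-h-|y-x+R_0e|,$$
$$\varphi_h^\pm=(1\pm C_1\lambda)\,q\,\big(\theta_h^\pm\mp C_2(\theta_h^\pm)^2/R_0\big).$$
The balls $D_h=\{\theta_h^+<0\}$ and $W_h=\{\theta_h^->0\}$ both have $x-he$ on their boundary.

**Lemma 2.5 (Barriers).** *Let $a$ be constant. For suitable $C_1,C_2$:*

1. *In $B_\rho(x)$ we have $\pm\mathcal L_a\varphi_h^\pm\ge cq\lambda/\rho$, $|\nabla\varphi_h^\pm+qe|\le C\lambda q$, and $|D^2\varphi_h^\pm|\le Cq\lambda/\rho$.*
2. *In $B_\rho(x)\setminus B_{\rho/4}(x)$ we have $\theta_h^+>0$ where $s\le\eta$, and $\theta_h^-<0$ where $s\ge-2\eta$.*
3. *On $\partial B_{\rho/2}(x)$ we have $\varphi_h^+\ge qs_-+\eta$ where $s\le\eta$, and $\varphi_h^-\le qs_--\eta$ where $\theta_h^-\ge0$.*

*Proof.* Item 1 follows from $|D^2\theta_h^\pm|\le2/R_0$ when $C_2$ is large. Next, in $B_\rho(x)$,
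$$\pm\theta_h^\pm\ge\mp s+\lambda|y^\perp|^2/(3\rho)-2\eta.$$
Outside $B_{\rho/4}(x)$, either $|y^\perp|\ge\rho/8$ or $|s|\ge\rho/8$. In both cases we obtain item 2, together with
$$(1+\lambda)\theta_h^+\ge s_-+c\lambda\rho\ \text{ if }s\le\eta,\qquad(1-\lambda)\theta_h^-\le s_--c\lambda\rho\ \text{ if }\theta_h^-\ge0.$$
Since $cq\lambda\rho\ge\eta$, item 3 follows when $C_1$ is large. ∎

**Corollary 2.6 (Flat tests for smooth coefficients).** *Let $a$ be constant, or let $a=A$ and $\rho\le c\lambda$. Let $q\ge\lambda$ and $\ell\le\eta=\lambda^3\rho$. The coefficients pass $\mathrm{Slow}(\ell,\tau)$ if $\ell/\tau>\sup V$, and $\mathrm{Fast}(\ell,\tau)$ if $\ell/\tau<\inf V$. Here $V(y,\xi)$ is taken over $y\in B_\rho(x)$ and $|\xi+qe|\le C\lambda q$.*

*Proof.* Use the barriers $\varphi^\pm_{h(t)}$ on $B_{\rho/2}(x)$. The function $h$ decreases at a constant rate lying strictly between $\ell/\tau$ and the supremum (resp. infimum) of $V$. When $a=A$, take the barriers built for the Laplacian. The extra term $\nabla A\cdot\nabla\varphi=O(q)$ is absorbed by Lemma 2.5(1). ∎

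## 3. Comparison principle for viscosity flows

Given $r>0$ and $\lambda$, we use the scales
$$\rho=\lambda^{15}r,\qquad\eta=\lambda^{18}r,\qquad\mu=\lambda^{20}r,\qquad\tau=\lambda^{25}r.\tag{3.1}$$

### 3.1 A single time step

**Lemma 3.1 (Common slope).** *Let $a$ be constant, $1\le Q\le1/\lambda$, and $s=y\cdot e$. Let $u_1,u_2\in H^1(B_r)$ be nonnegative, and suppose that*

- *$u_1\le Qr$, $\mathcal L_au_1\le Q/r$ and $u_1\le u_2+Q\mu$ in $B_r$;*
- *$u_1=0$ in $B_{r/4}((r/4+2\mu)e)$;*
- *$\mathcal L_au_2\ge-Q/r$ in $B_{r/4}(-(r/4+2\mu)e)$.*

*Then there is $q\in[0,CQ]$ such that $u_1\le qs_-+CQ\mu$ and $u_2\ge qs_--CQ\mu$ in $B_{2\rho}$.*

*Proof.* Let $r'=\lambda^{10}r$, so that $r'^2/r=\rho^2/r'=\mu$. A radial barrier around the ball where $u_1$ vanishes gives $u_1\le C_1Q(s_-+\mu)$ in $B_{2r'}$.

The half-ball $G=B_{r'}(-6\mu e)\cap\{s<-6\mu\}$ lies in the ball where $u_2$ is a supersolution. Let $u$ solve $\mathcal L_au=0$ in $G$ with boundary values $(u_1-8C_1Q\mu)_+$. These vanish on the flat part of $\partial G$. The maximum principle gives
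$$u_1-CQ\mu\le u\le u_2+CQ\mu,\qquad0\le u\le CQr'\quad\text{in }G.$$
By regularity up to the flat boundary, there is $q\in[0,CQ]$ with $|u+q(s+6\mu)|\le CQ\rho^2/r'$ in $G\cap B_{2\rho}$. In $B_{2\rho}\setminus G$ we have $s\ge-6\mu$, and the claims are immediate. ∎

**Lemma 3.2 (One step).** *Let $x_1\in S_1(t+\tau)$ and $0<|x_2-x_1|<r$. Put $e=(x_2-x_1)/|x_2-x_1|$ and $s_i=(y-x_i)\cdot e$. Suppose:*

*(a) $(S_1(t)\cap B_\rho(x_1))+B_r\subset S_2(t)$, and $S_1(t+\tau)\cap B_{r-\mu}(x_2)=\emptyset$.*

*(b) In $B_\rho(x_1)$, $p_1(t+\tau)\le q_1(s_1)_-+\eta$ and $f_1\le\eta/\rho^2$. In $B_\rho(x_2)$, $p_2(t)\ge q_2(s_2)_--\eta$.*

*(c) For some $\ell$, with window $(\rho,\eta)$, $S_1$ passes $\mathrm{Slow}(\ell,\tau)$ at $(x_1,e,q_1)$ and $S_2$ passes $\mathrm{Fast}(\ell+\lambda\tau,\tau)$ at $(x_2,e,q_2)$.*

*Then $x_2\in S_2(t+\tau)$.*

*Proof.* By (a), $s_1<\mu+\rho^2/r<\eta$ on $S_1(t+\tau)\cap B_\rho(x_1)$. Since $x_1$ is wet at time $t+\tau$, the first hypothesis of Slow must fail. So there is $y_*\in S_1(t)\cap B_\rho(x_1)$ with $s_1(y_*)\ge-\ell$. By (a), $B_r(y_*)\subset S_2(t)$.

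Let $y\in B_\rho(x_2)$ satisfy $s_2(y)<-\ell-\lambda\tau$. Then $0<(y-y_*)\cdot e<r-\lambda\tau$, and the orthogonal part of $y-y_*$ has length at most $2\rho$. As $4\rho^2<\lambda\tau r$, we get $y\in B_r(y_*)$. Thus Fast applies. ∎

### 3.2 Local comparison and well-posedness

The next lemma uses the classical fact that a geometric mean of positive supersolutions is a supersolution.

**Lemma 3.3 (Strict supersolutions).** *Let $U$ be a bounded open subset of a slab of width $H\ge1$. Let $u\ge0$ solve $\mathcal L_Au=f$ in $U$. Let $0<\mu<1\le P$, $0<\delta<1/2$ and $\beta=\delta/\log(CP/\mu)$. There is $\tilde u\in C^2(U)$ with*
$$\min(u+\mu,2P)\le\tilde u\le e^\delta(u+\mu)$$
*such that, wherever $\tilde u\le P$,*
$$\mathcal L_A\tilde u\ge(1-\beta)f+c\beta H^{-2}(\tilde u+|\nabla\tilde u|).$$

*Proof.* Let $\psi\in H_0^1(U+B_1)$ solve $\mathcal L_A\psi=1$. Then $0\le\psi\le CH^2$; see (4.3) below. Put $h=2P(1+H^{-2}\psi)$. In $U$ we have $2P\le h\le CP$, $\mathcal L_Ah\ge cH^{-2}h$ and $|\nabla\log h|\le C$.

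Set $v=u+\mu$ and $\tilde u=v^{1-\beta}h^\beta$. The two-sided bound follows from the choice of $\beta$. Moreover,
$$\frac{\mathcal L_A\tilde u}{\tilde u}=(1-\beta)\frac fv+\beta\frac{\mathcal L_Ah}h+\beta(1-\beta)A\,|\nabla\log v-\nabla\log h|^2.$$
The last two terms add up to at least $c\beta H^{-2}(1+|\nabla\log\tilde u|)$. Where $\tilde u\le P$ we have $v\le h$, and hence $\tilde u\ge v$. ∎

**Proposition 3.4 (Local comparison).** *Let $S_1$ be a subflow for $(A_1,V_1,f_1)$ and $S_2$ a superflow for $(A_2,V_2,f_2)$. Let $P,H\ge1$, $\delta\le c$ and $r\le c(\delta/PH)^3$. Let $N$ be $\mathbb R^d$ or an open half-space, $x\in N$, $R_*=(T+1)r^{-53}$ and $N_0=N\cap B_{R_*}(x)$. Assume:*

1. *$S_1(T)\cap N_0$ lies in a slab of width $H$. In $N_0$ we have $p_1(T)\le P$, $f_1\le P$, and $f_1(y)\le(1+\sqrt r)f_2(y')+r^{42}$ for $|y-y'|\le r$.*
2. *On $(S_1(T)\cap N_0)+B_1$ we have $|A_1-A_2|+|\nabla A_1-\nabla A_2|\le r$, and $|V_1-V_2|\le r$ for $q\le r^{-2}$.*
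3. *For $y\in\partial N\cap B_{R_*}(x)$ we have $B_5(y)\subset S_2(0)$, and $p_1(y,T)\le(1+\delta)p_2(y',0)$ for $|y-y'|\le r$.*
4. *$(S_1(0)\cap N_0)+B_r\subset S_2(0)$.*

*If $x\in S_1(T)$, then $x\in S_2((1+C\delta)T+r)$.*

*Proof.* Take $\lambda=r^2$ in (3.1), so that $\mu=r^{41}$ and $\tau=r^{51}$. Stop $S_1$ at time $T$. Let $M=1+C_0\delta$ with $C_0$ large, and let $N_k=N\cap B_{R_*-3k/r}(x)$. It suffices to prove by induction that
$$(S_1(k\tau)\cap N_k)+B_r\subset S_2(Mk\tau),\qquad k\le\lceil T/\tau\rceil.$$
Assume this for $k$, and put $E_1=S_1((k+1)\tau)$ and $E_2=S_2(Mk\tau)$. Let $x_1\in E_1\cap N_{k+1}$ and $|x_2-x_1|<r$. We may assume $x_2\notin E_2$. By hypothesis 3, $B_4(x_1)\subset N$. Write $p_i$ for the pressure of $E_i$.

*Step 1: the gap almost persists.* Let $y'\notin E_2$ be within $r$ of $\overline N\cap\overline B_{1/r}(x_1)$. Then $B_{2r}(y')\subset N_k$ by hypothesis 3, and $B_r(y')$ misses $S_1(k\tau)$. Since $CP\tau/r\le\mu$, Lemma 2.2(b) shows that $B_{r-\mu}(y')$ misses $E_1$. Thus
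$$\big(E_1\cap\overline N\cap\overline B_{1/r}(x_1)\big)+B_{r-\mu}\subset E_2,$$
and hypothesis (a) of Lemma 3.2 holds.

*Step 2: the pressures are ordered.* Let $e$ be the direction of $x_2-x_1$ and $z=(r-2\mu)e$. We claim that
$$p_1\le(1+C\delta)\big(p_2(\cdot+z)+\mu\big)\quad\text{in }B_1(x_1).\tag{3.2}$$
Apply Lemma 3.3 to $u=p_2(\cdot+z)$, with coefficient $\tilde A=A_2(\cdot+z)$, in $U=E_1\cap N\cap B_{1/r}(x_1)$. Put $\chi=r^2\log(P/\mu)|y-x_1|^2$. For a smooth set $E'\Subset E_1$, let $m$ be the maximum of $p_{E'}/(e^\chi\tilde u)$ over $\overline{E'\cap U}$, where $p_{E'}$ is computed with $(A_1,f_1)$.

Suppose $m>1+2\delta$. The maximum is not attained on $\partial E'$, nor on $\partial N$ (by hypothesis 3), nor on $\partial B_{1/r}(x_1)$ (where $e^\chi\tilde u\ge P$). So it is attained at an interior point, and there $\tilde u\le P$.

We have $\mathcal L_{A_1}=(A_1/\tilde A)\mathcal L_{\tilde A}+O(r)\cdot\nabla$ and $|\nabla\chi|+|D^2\chi|\le Cr\log(P/\mu)$. The choice of $r$ makes these errors small compared with $\beta H^{-2}$. At the maximum point, therefore,
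$$\mathcal L_{A_1}(me^\chi\tilde u)\ge m(1-Cr)(1-\beta)f_2(\cdot+z)+c\beta H^{-2}\mu>f_1.$$
This is impossible at a minimum of $me^\chi\tilde u-p_{E'}$. Hence $m\le1+2\delta$, and letting $E'\uparrow E_1$ gives (3.2).

*Step 3: the speeds are ordered.* We use the identity
$$-\Delta(\sqrt A\,p)=A^{-1/2}\mathcal L_Ap-(\Delta\sqrt A)\,p.$$
By this identity and (3.2), the functions
$$u_1=\frac{(\sqrt{A_1}\,p_1)(x_1+\cdot)}{\sqrt{A_1(x_1)}},\qquad u_2=(1+C\delta)\frac{\big(\sqrt{A_2}\min(p_2,P)\big)(x_1+z+\cdot)}{\sqrt{A_2(x_1+z)}}$$
satisfy the hypotheses of Lemma 3.1 for the Laplacian, with $Q=CP/r$. Let $q$ be the resulting slope. Since $|x_1+z-x_2|\le2\mu$ and $CQ(\mu+\rho^2)\le\eta$, hypothesis (b) of Lemma 3.2 holds with $q_1=\max(q,\lambda)$ and $q_2=q/(1+C\delta)$.

Let $v=V_1(x_1,q)$. By Corollary 2.6, $S_1$ passes $\mathrm{Slow}((1+Cr)v\tau,\tau)$, and $S_2$ passes $\mathrm{Fast}((1-C\delta)vM\tau,M\tau)$. If $q_2<\lambda$, use Lemma 2.2(a) for the latter. For large $C_0$, Lemma 3.2 applies to $S_1$ and $t\mapsto S_2(Mt)$, and it completes the induction. ∎

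**Corollary 3.5 (Well-posedness).** *Let $\log f$ be Lipschitz.*

*(a) If $S_1$ is a subflow and $S_2$ a superflow in the same medium, and $S_1(0)\subset S_2(0)$, then $S_1(t)\subset S_2(t')$ for $t<t'$.*

*(b) If also $f\in L^d$, then in every medium there is a flow on $[0,\infty)$ from any bounded open set. Its arrival time $\mathcal T(y)$ is uniquely determined, Lipschitz in $y$, and continuous in the medium.*

*(c) In the setting of (b), changing the medium outside $\{\mathcal T\le t\}+B_2$ changes neither the set $\{\mathcal T\le t\}$ nor the values of $\mathcal T$ on it.*

*Proof.* For (a), apply Proposition 3.4 with $N=\mathbb R^d$ to $S_1$ and $S_2(\Lambda r+\cdot)$. Let $r\to0$ and then $\delta\to0$.

For (b), we have $p_E\le C\|f\|_{L^d}\operatorname{diam}E$. By Lemma 2.2(b), the diameter of a subflow grows at most exponentially, so Lemma 2.3 applies. The Lipschitz bound follows from Lemma 2.2(a). The argument for (a), applied to two nearby media, gives continuity.

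For (c), that argument compares the two flows in both directions as long as they stay in $\{\mathcal T\le t\}+B_1$. By (2.1), they do so until slightly after time $t$. ∎

## 4. The random environment and interior homogenization

### 4.1 The random environment

An event depending on $L$ holds *with overwhelming probability* (w.o.p.) if its complement has probability at most $C_nL^{-n}$ for every $n$. Let $\bar A$ be the homogenized matrix of $A$. Let $\bar F=\mathbb EF(0)$, or the cell average in the periodic case.

**Theorem 4.1** ([GO, Corollary 2]; see also [AKM]). *Let $d\ge2$, and let $A$ be uniformly elliptic, stationary, and of unit range of dependence. There are correctors $\phi_i$ and skew-symmetric flux correctors $\sigma_i$ such that, with $J_i=A(e_i+\nabla\phi_i)$,*
$$J_i=\bar Ae_i+\nabla\cdot\sigma_i,\qquad-\Delta\sigma_{ijk}=\partial_jJ_{ik}-\partial_kJ_{ij},\tag{4.1}$$
*and $\mathbb E\exp\big(c\|(\phi,\sigma)\|_{L^2(B_1(y))}/\log^{1/2}(2+|y|)\big)\le C$ for all $y$.*

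For $K\ge2$, call a medium *$K$-good* in a ball if the first equation in (4.1) has a solution there, with $\sigma_i$ skew and $|\phi_i|,|\sigma_i|\le K$. By Caccioppoli's inequality, this condition defines a closed subset of $\Sigma$.

Interior estimates turn the $L^2$ bounds of Theorem 4.1 into pointwise bounds. So for any fixed $\kappa_0,m>0$, the medium is $L^{\kappa_0}$-good in $B_{L^m}$ w.o.p. In the periodic case this holds because the correctors are bounded.

We also have, w.o.p. in $n$,
$$F-\bar F=\nabla\cdot\Psi,\qquad|\Psi|\le n^{2/3}\ \text{ in }B_n.\tag{4.2}$$
To see this, take $\Psi=e_1\int_0^{y_1}(F-\bar F)\,dy_1$. Split the integral into even and odd unit intervals, and apply Hoeffding's inequality at the points of a $1/n$-net. In the periodic case, take $\Psi$ periodic.

### 4.2 Interior homogenization

If $U$ is a bounded open subset of a slab of width $H$, and $v\in H_0^1(U)$ solves $\mathcal L_Av=\nabla\cdot h+g$, then
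$$\|v\|_\infty\le C(H\|h\|_\infty+H^2\|g\|_\infty).\tag{4.3}$$
Indeed, for $y\in U$ let $v'$ solve the same problem in $U\cap B_{2H}(y)$. It satisfies (4.3) by the usual $L^\infty$ estimate. The functions $(v-v')_\pm$ are subsolutions in $B_{2H}(y)$ that vanish on a fixed fraction of this ball. The weak Harnack inequality gives $|v-v'|(y)\le(1-c)\|v-v'\|_\infty$, and (4.3) follows.

**Lemma 4.2 (Corrected barriers).** *Let $U$ be as above, and let the medium be $K$-good in a ball containing $\overline U$. For each $\bar v\in C^2(\overline U)$ there is $v$ with*
$$\mathcal L_Av=\mathcal L_{\bar A}\bar v,\qquad|v-\bar v|\le CK(\|\nabla\bar v\|_\infty+H\|D^2\bar v\|_\infty)\quad\text{in }U.$$
*Hence $\bar v$ can be used in the maximum principle for $\mathcal L_A$, up to an additive error of this size.*

*Proof.* By (4.1) and the skew-symmetry of $\sigma_i$,
$$\mathcal L_A(\bar v+\phi_i\partial_i\bar v)=\mathcal L_{\bar A}\bar v-\nabla\cdot\big((A\phi_i-\sigma_i)\nabla\partial_i\bar v\big).$$
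Remove the last term by solving a Dirichlet problem in $U$, and use (4.3). ∎

**Lemma 4.3 (Changing the medium behind the front).** *There is $\gamma(d,\Lambda)\in(0,1)$ with the following property. Let $E$ lie in a slab of width $H\ge w\ge K$, and let $A_1,A_2$ be $K$-good in a ball containing $\overline E$. Suppose that they agree outside a set $Z$ with $Z+B_w\Subset E$. Suppose also that $|\nabla\log f|\le C/w$ and $p_E^{A_2}\le P/4$, where $P\ge8$. If $\mu<1$, $\delta<1/2$ and*
$$(K/w)^\gamma\le c\,\delta\,(w/H)^2/\log(CP/\mu),$$
*then $p_E^{A_1}\le(1+C\delta)(p_E^{A_2}+\mu)$.*

*Proof.* Let $\tilde u\le P$ be given by Lemma 3.3 for $u=p_E^{A_2}$. Let $p'=p_{E'}^{A_1}$, where $E'$ is smooth and $Z+B_w\Subset E'\Subset E$. Let $m=\max p'/\tilde u$ be attained at $y$, and suppose $m>1/(1-\beta)$. Since $m\tilde u$ is a strict supersolution for $A_2$, we must have $y\in\overline Z$.

Put $B=B_{w/2}(y)$. The hypothesis on $f$ gives $p'\ge cw^2\sup_{B_w(y)}f$ in $B_{3w/4}(y)$. By Harnack's inequality, $p'$ is comparable to $p'(y)$ in that ball.

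Let $v$ solve $\mathcal L_{A_2}v=f$ in $B$, with $v=p'$ on $\partial B$. Then $m\tilde u-v\ge0$ on $\partial B$, and $\mathcal L_{A_2}(m\tilde u-v)\ge c\beta H^{-2}p'(y)$ in $B$. Therefore
$$p'(y)-v(y)\ge c\beta(w/H)^2p'(y).\tag{4.4}$$

Now let $\bar v$ solve $\mathcal L_{\bar A}\bar v=f$ in $B$, with the same boundary values. After rescaling $B$ to unit size, $p'$, $v$ and $\bar v$ have $C^{\gamma'}(\overline B)$ norms at most $Cp'(y)$, for some $\gamma'(d,\Lambda)>0$. At rescaled distance $\nu$ from $\partial B$, the $C^2$ norm of $\bar v$ is at most $C\nu^{-2}p'(y)$. Lemma 4.2, applied to both media in the smaller ball, gives
$$|p'(y)-v(y)|\le C(\nu^{\gamma'}+\nu^{-2}K/w)\,p'(y).$$
Optimizing in $\nu$ contradicts (4.4), with $\gamma=\gamma'/(2+\gamma')$. Thus $m\le1/(1-\beta)$. Let $E'\uparrow E$. ∎

### 4.3 Flat tests and comparison at large scales

In this subsection, all media are $K$-good in a ball containing the sets considered.

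**Lemma 4.4 (Passing to a larger scale).** *Let $q\ge\lambda$, $1\le\ell_0\le\rho_0\le c\sqrt\rho$ and $\eta_0\ge C(1+q)(K+\ell_0)$. Suppose the medium passes $\mathrm{Slow}(\ell_0,\tau_0)$, with window $(\rho_0,\eta_0)$, at all $(x',e',q')$ such that*
$$x'\in B_\rho(x),\qquad|e'-e|\le C\lambda,\qquad|q'/q-1|\le C\lambda.$$
*Then it passes $\mathrm{Slow}(\ell,\tau)$ at $(x,e,q)$, with window $(\rho,\eta)=(\rho,\lambda^3\rho)$, whenever*
$$\ell_0/\lambda\le\ell\le\eta,\qquad\ell/\tau\ge(1+C\lambda)\ell_0/\tau_0.$$
*The same holds for Fast, with the last condition replaced by $\ell/\tau\le(1-C\lambda)\ell_0/\tau_0$.*

*Proof.* We use the notation of Lemma 2.5 with $a=\bar A$, and take the initial time to be $0$. On balls of radius $\rho_0$, the functions $\theta_h^\pm$ differ from their tangent planes by at most $\lambda\ell_0/2$. The error in Lemma 4.2 for $\varphi_h^\pm$ is at most $CKq$.

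*Slow.* Extend $S$ as a constant to negative times, and put
$$h(t)=\ell-(1+\lambda)\ell_0(1+t/\tau_0).$$
Then $h(\tau)>0$, so it suffices to show that $D_{h(t)}\cap B_\rho(x)$ is dry for $-\tau_0\le t\le\tau$. This holds for $t\le0$. By Lemma 2.5(2), it can fail only at points of $B_{\rho/4}(x)$.

Suppose it fails. By (2.1), we can choose a failure time $t_1$ so close to the infimum of such times that the claim holds at $t_1-\tau_0$, and $D_{h(t_1)-\ell_0}\cap B_\rho(x)$ is dry at $t_1$. Take $x'\in S(t_1)\cap D_{h(t_1)}\cap B_{\rho/4}(x)$. Let $e'$ point from $x'$ to the center of the balls $D_h$, and let $s'=(y-x')\cdot e'$. In $B_{\rho_0}(x')$ we have
$$S(t_1-\tau_0)\subset\{s'<-\ell_0\},\qquad S(t_1)\subset\{s'<2\ell_0\}.$$
By Lemmas 2.5 and 4.2, at the wet points of this ball,
$$p(t_1)\le\varphi^+_{h(t_1)-\ell_0}+CKq\le(1+C_1\lambda)q\,s'_-+\eta_0.$$
Also $f\le\lambda^3/\rho\le\eta_0/\rho_0^2$. The small-scale test gives $x'\notin S(t_1)$, a contradiction.

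*Fast.* Put $h_k=\ell-k(1-\lambda)\ell_0$. The first $k$ with $h_k<0$ satisfies $k\tau_0\le\tau$. So it suffices to show, up to this $k$, that $W_{h_k}\cap B_\rho(x)\subset S(k\tau_0)$. This holds for $k=0$.

Assume it for $k$, and take $x'\in(W_{h_{k+1}}\setminus W_{h_k})\cap B_\rho(x)$. If $x'\notin B_{\rho/4}(x)$, it is wet at time $0$ by Lemma 2.5(2). Otherwise, let $e'$ be the outward radial direction of $W_{h_k}$ at $x'$. In $B_{\rho_0}(x')$ we have $\{s'<-\ell_0\}\subset W_{h_k}$ and
$$p(k\tau_0)\ge(\varphi^-_{h_k})_+-CKq\ge(1-C_1\lambda)q\,s'_--\eta_0.$$
The small-scale test gives $x'\in S((k+1)\tau_0)$. ∎

**Lemma 4.5 (Rough speed bounds).**

*(a) Lemma 2.2(b) holds for all $r\ge10$, with $CQh$ replaced by $CKQh+2$.*

*(b) Let $\rho\ge CK^2$ and $1/\lambda\le\ell\le\lambda^3\rho$. With window $(\rho,\lambda^3\rho)$, and at every slope $q\ge0$, the medium passes $\mathrm{Slow}(\ell,\tau)$ if $\ell/\tau\ge K^C(1+q)$. It passes $\mathrm{Fast}(\ell,\tau)$ if $\ell/\tau\le K^{-C}(1+q)$.*

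*Proof.* (a) Suppose $B_R(x)$ is dry, with $r/2\le R\le r$. As long as $B_{R-1}(x)$ stays dry, the second barrier in the proof of Lemma 2.2, corrected by Lemma 4.2, gives $p\le CKQ$ in $B_{R+2}(x)$. Apply Lemma 2.2(b) to the unit balls inside $B_R(x)$, and use (2.1). It follows that $B_{R-1/2}(x)$ stays dry for a time $c/(KQ)$. Iterate.

(b) By the comments after Definition 2.4, we may assume $q\ge\lambda$. We apply Lemma 4.4 with $\ell_0=1$ and $\eta_0=CK(1+q)$.

For Slow, take $\rho_0=1$. The hypotheses of the test say that $B_1(x')$ is dry and that $p,f\le2\eta_0$ there. Lemma 2.2(b) allows $\tau_0=c/\eta_0$.

For Fast with $q\le1$, Lemma 2.2(a) allows $\tau_0=C$. For $q>1$, take $\rho_0$ to be a large multiple of $K$. The hypotheses give $p\ge q$ on a ball of radius $K$ at depth $CK$ in the wet half-ball. Applying the weak Harnack inequality along a chain of $O(\log K)$ balls, we get $p\ge qK^{-C}$ in $B_{1/2}(x'-2e')$. Lemma 2.2(c) allows $\tau_0=K^C/q$. ∎

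We now compare two flows, each of which moves either in a good medium or with the constant matrix $\bar A$. Suppose that their sources have the form $\bar f+\nabla\cdot\Psi_i$, where $\bar f(y)\le(1+\delta)\bar f(y')$ for $|y-y'|\le r$, and $0\le\delta\le1$. Write $\bar p_E$ for the pressure with data $(\bar A,\bar f)$. Let $\zeta$ be a standard mollifier supported in $B_\mu$.

**Lemma 4.6 (Homogenization in rough sets).** *Let $E_0+B_r$ lie in a slab of width $H\ge r$. Suppose $\bar p_{E_0}\le Qr$ and $|z|+\mu\le r$. Put $u=\zeta*\bar p_{E_0}$ and $\mathcal E=C(KQrH/\mu^2+H\max_i\|\Psi_i\|_\infty)$. For either of the two sets of data,*
$$E+z+B_\mu\subset E_0\ \Longrightarrow\ p_E\le(1+\delta)u(\cdot+z)+\mathcal E,$$
$$E_0+z+B_\mu\subset E\ \Longrightarrow\ u(\cdot-z)\le(1+\delta)p_E+\mathcal E.$$

*Proof.* We have $|D^ku|\le CQr\mu^{-k}$. In the first case, $(1+\delta)\mathcal L_{\bar A}u(\cdot+z)\ge\bar f$ in $E$. In the second, $\mathcal L_{\bar A}u(\cdot-z)\le(1+\delta)\bar f$ everywhere, and $\{u(\cdot-z)>0\}\subset E$. Apply Lemma 4.2 in $E$ and in $\{u(\cdot-z)>0\}$, respectively. Control the contribution of $\Psi_i$ by (4.3). ∎

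**Proposition 4.7 (Large-scale comparison).** *Let $S_1$ be a subflow and $S_2$ a superflow as above. Use the scales (3.1), with $1\le Q\le1/\lambda$, $K\le1/\lambda$ and $\mu\ge4$. Assume:*

1. *The set $S_1(T)+B_{3r}$ lies in a slab of width $H$. On it, $p_1(T)\le Qr$, $\bar p_{S_1(T)+B_r}\le Qr$, and $f_1,\bar f\le Q/r$. Moreover, $\mathcal E\le\mu$.*
2. *For all $x_1,x_2\in S_1(T)+B_r$, all $e$, and all $q\ge0$ with $cr\inf\bar f-\lambda\le q\le CQ$, there is $\ell$ such that $S_1$ passes $\mathrm{Slow}(\ell,\tau)$ at $(x_1,e,(1+\delta)q)$ and $S_2$ passes $\mathrm{Fast}(\ell+\lambda\tau,M\tau)$ at $(x_2,e,q/(1+\delta))$.*
3. *$S_1(0)+B_r\subset S_2(0)$.*

*Then $S_1(T)\subset S_2(M(T+\tau))$.*

*Proof.* Stop $S_1$ at time $T$. We show by induction that $S_1(k\tau)+B_r\subset S_2(Mk\tau)$. Let $E_1,E_2,x_1,x_2,e$ be as in the proof of Proposition 3.4. Lemma 4.5(a), or Lemma 2.2(b) for constant coefficients, gives $E_1+B_{r-\mu}\subset E_2$. This yields hypothesis (a) of Lemma 3.2.

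Let $E_0=E_1+B_{r/2}$ and $u=\zeta*\bar p_{E_0}$. Then $u=0$ in $B_{r/2-2\mu}(x_2)$, and $\mathcal L_{\bar A}u=\zeta*\bar f$ in $B_{r/2-\mu}(x_1)$. Apply Lemma 3.1 with $u_1=u_2=u$, centered at the midpoint $x_0$ of $x_1$ and $x_2$. It gives a slope $q\le CQ$.

A quadratic barrier in $B_{r/2-\mu}(x_1)$ gives $u(x_0-\rho e)\ge cr\rho\inf\bar f$. Hence $q\ge cr\inf\bar f-\lambda$.

Take $z=(r/2-2\mu)e$. Both $x_1+z$ and $x_2-z$ lie within $2\mu$ of $x_0$. The first part of Lemma 4.6 applies to $E_1$ and the second to $E_2$. They give hypothesis (b) of Lemma 3.2, with $q_1=(1+\delta)q$ and $q_2=q/(1+\delta)$. That lemma completes the induction. ∎

## 5. The effective velocity

Let $\kappa=\gamma/1000$, with $\gamma$ from Lemma 4.3. For large $L$, set
$$H=L^{1+\kappa},\quad w=L^{1-\kappa},\quad\delta=L^{-\kappa/4},\quad R=L^{600},\quad K=L^{\kappa_0}.$$
Here $\kappa_0(d,\Lambda)>0$ is so small that each of the finitely many powers $K^C$ below is at most $L^{\kappa/8}$.

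### 5.1 The cell problem

Fix a unit vector $e$ and $q\in[1/K,K]$, and let $s=y\cdot e$. Define
$$\Pi=\{|y^\perp|<R,\ -H<s<-L\},\qquad f=\frac{q\,e\cdot\bar Ae}{L}\exp\Big(-\frac{|s+H/2|+(|y^\perp|-R)_+}{L}\Big).$$
The source is concentrated in the middle of $\Pi$. In $\{s>-H/4\}$ it is smaller than any power of $1/L$.

For a bounded open set $Z\supset\Pi$, let $S_Z$ be a flow from $Z$ with this source (Corollary 3.5). Let $\mathcal T_Z$ be its arrival time at the origin. Lemma 2.2(a) gives $\mathcal T_Z\le\Lambda L$. Put
$$\mathcal T=\mathcal T_\Pi,\qquad v_L(q,e)=L/\mathbb E\mathcal T\ge\Lambda^{-1}.$$
Let $\mathcal G$ be the event that the medium is $K$-good in $B_{5R}$. It holds w.o.p. Write $\Xi_h=\{|s+H/2|<H/2+h\}$.

**Lemma 5.1 (Basic bounds).** *Let $\omega\in\mathcal G$, $L\le h\le H/100$ and $\Pi\subset Z\subset\Xi_h\cap B_{3R}$. For $t\le4\Lambda L$, we have $S_Z(t)\subset\Xi_{h+CK^2L}\cap(Z+B_{L^3})$ and $p(t)\le CqH$. For $s>-H/2$ and $|y^\perp|\le R/H$,*
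$$q(s_--CL)\le p(t)\le q(s_-+Ch+CK^2L).$$
*Moreover, $\mathcal T\ge cL/K^2$.*

*Proof.* The function
$$\Theta=q\big(H/2-|s+H/2|-Le^{-|s+H/2|/L}\big)$$
is $C^2$, and $\mathcal L_{\bar A}\Theta\ge f$, with equality for $|y^\perp|\le R$. Its error in Lemma 4.2 is at most $CKqH/L\le qL$. So whenever the wet set lies in $\Xi_{h'}\cap B_{4R}$ with $h'\le H$, we have $p\le\Theta+q(h'+CL)$.

For the lower bound, apply Lemma 4.2 in $\Pi$ to
$$\Theta-qL-qHR^{-2}\big(|y^\perp|^2+C(H^2-s^2)\big).$$
This function is a subsolution for $\bar A$, and it is nonpositive on $\partial\Pi$.

It remains to confine the flow. While it lies in $\Xi_{H/10}\cap B_{4R}$, we have $p\le CKH$. Apply Lemma 4.5(a), with $Q=CK$, to dry balls of radius $H/100$ tangent to the two faces of $\Xi_h$. The flow advances beyond these faces by at most $CK^2t+2$. By Lemma 2.2(b), it advances in any direction with speed at most $CKH$. By (2.1), the confinement therefore persists up to time $4\Lambda L$. The same argument, for a ball tangent to $\{s=-L\}$, gives the lower bound on $\mathcal T$. ∎

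### 5.2 Concentration of the arrival time

Call an open set $Z$ *admissible* if $\Pi\subset Z\subset\Xi_{K^3L}\cap B_{2R}$.

**Lemma 5.2 (Two media).** *Let $Z$ be admissible and $\omega,\omega'\in\mathcal G$.*

*(a) We have $S_Z^\omega(2w)\subset S_Z^{\omega'}(K^Cw)$.*

*(b) If $\omega=\omega'$ outside $Z+B_2$, then $|\mathcal T_Z(\omega)-\mathcal T_Z(\omega')|\le Cw$.*

*Proof.* (a) Apply Proposition 4.7 to $S_Z^\omega$ and $S_Z^{\omega'}(\Lambda w+\cdot)$. Take
$$r=w,\qquad\lambda=L^{-3\kappa},\qquad Q=CKH/w,\qquad\bar f=f,\qquad\Psi_i=0,$$
with slab width $2H$ and with the parameter $\delta$ there equal to $1$. Then $\mu=L^{1-61\kappa}$ and $\mathcal E\le CK^2L^{124\kappa}\le\mu$. Lemma 5.1, together with the supersolution $\Theta$, gives the rest of hypothesis 1. Lemma 4.5(b) gives hypothesis 2 with $M=K^C$.

(b) Let $S_1=S^\omega_{Z+B_{2w}}$, $S_2=S_Z^{\omega'}(3\Lambda w+\cdot)$ and $T=\mathcal T_Z(\omega)+1$. Run the proof of Proposition 3.4 with $N=\mathbb R^d$, $x=0$, $P=CKH$, $r=L^{-10}$, slab width $2H$, and $L^{-\kappa}$ in place of $\delta$. Only hypothesis 2 of that proposition fails, and it is used in Steps 2 and 3 alone.

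Step 3 involves only $B_1(x_1)$, where the two media agree because $x_2\notin Z+B_{3w}$.

For Step 2, note that $E_1\supset Z+B_{2w}$. Since $(K/w)^\gamma\le L^{-\gamma/2}\ll L^{-5\kappa}/\log L$, Lemma 4.3 gives
$$p_{E_1}^\omega\le(1+CL^{-\kappa})\big(p_{E_1}^{\omega'}+\mu\big).$$
Now apply the argument of Step 2 to $p_{E_1}^{\omega'}$ and $p_{E_2}^{\omega'}$, which belong to the same medium. This proves (3.2).

We conclude that $\mathcal T_Z(\omega')\le(1+CL^{-\kappa})T+Cw\le\mathcal T_Z(\omega)+Cw$. The reverse inequality follows by symmetry. ∎

**Proposition 5.3 (Concentration).** *We have $|\mathcal T/\mathbb E\mathcal T-1|\le\delta$ w.o.p., uniformly in $e$ and $q\in[1/K,K]$.*

*Proof.* Consider the compact set of points whose arrival time for $S_\Pi$ is at most $kw$. Let $Z_k$ be the interior of the union of the closed unit lattice cubes within distance $2$ of this set. Here $0\le k\le k_*:=\lceil\Lambda L/w\rceil$. On $\mathcal G$, each $Z_k$ is admissible.

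By Corollary 3.5, the event $\{Z_k=Z\}$ is Borel and belongs to $\mathcal F(Z)$. On this event, $\mathcal T\wedge kw$ is determined by the medium in $Z$. Let $\mathcal F_k$ consist of the events whose intersection with $\{Z_k=Z\}$ lies in $\mathcal F(Z)$ for every $Z$. These $\sigma$-fields form a filtration. The martingale $X_k=\mathbb E[\mathcal T\mid\mathcal F_k]$ ends at $X_{k_*}=\mathcal T$.

Since $S_\Pi(kw)\subset Z_k\subset S_\Pi(kw+C)$, comparison gives
$$|\mathcal T-\mathcal T\wedge kw-\mathcal T_{Z_k}|\le C.\tag{5.1}$$
For admissible $Z$, define
$$\widetilde{\mathcal T}_Z(\omega)=\Lambda L\wedge\inf\{\mathcal T_Z(\omega'):\omega'\in\mathcal G,\ \omega'=\omega\text{ outside }Z+B_2\}.$$
As $\mathcal G$ is compact, this is a lower semicontinuous function of the medium outside $Z+B_2$. It is therefore independent of $\mathcal F(Z)$. By Lemma 5.2(b),
$$|\mathcal T_Z-\widetilde{\mathcal T}_Z|\le Cw+\Lambda L\mathbf 1_{\mathcal G^c}.$$
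Put $\Phi(Z)=\mathbb E\mathcal T_Z$. Conditioning (5.1) on $\mathcal F_k$ yields
$$|X_k-\mathcal T\wedge kw-\Phi(Z_k)|\le Cw+CL\,\mathbb P(\mathcal G^c\mid\mathcal F_k).\tag{5.2}$$
When $Z_k$ is not admissible, the conditional probability equals one, and (5.2) is trivial.

Next fix $\omega\in\mathcal G$, and regard $Z=Z_k(\omega)$ and $Z'=Z_{k+1}(\omega)$ as deterministic sets. For every $\omega'\in\mathcal G$, Lemma 5.2(a) gives
$$Z\subset Z'\subset S_Z^\omega(2w)\subset S_Z^{\omega'}(K^Cw).$$
Hence $0\le\mathcal T_Z(\omega')-\mathcal T_{Z'}(\omega')\le K^Cw$. Averaging over $\omega'$, we obtain
$$|\Phi(Z_{k+1})-\Phi(Z_k)|\le K^Cw\quad\text{on }\mathcal G.\tag{5.3}$$

Since $\mathcal G$ holds w.o.p., (5.2) and (5.3) imply $\|X_{k+1}-X_k\|_{L^n}\le C_nK^Cw$ for every $n\ge2$. The set $Z_0$ is deterministic, so (5.2) also gives $\|X_0-\mathbb E\mathcal T\|_{L^n}\le C_nw$. By Burkholder's inequality,
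$$\|\mathcal T-\mathbb E\mathcal T\|_{L^n}\le C_nK^Cw\sqrt{k_*}\le C_nK^CL^{1-\kappa/2}.$$
Since $\mathbb E\mathcal T\ge cL/K^2$, Markov's inequality finishes the proof. ∎

### 5.3 Existence and continuity of the effective velocity

From now on $\lambda=L^{-602}$. Call $(q',e')$ *close* to $(q,e)$ if $|q'/q-1|\le\delta$ and $|e'-e|\le1/(2R)$.

**Lemma 5.4 (Sharp flat tests).** *Fix $m$, a unit vector $e$, and $q\in[1/K,K]$. The following holds w.o.p. For all $x\in B_{L^m}$, all $(q',e')$ close to $(q,e)$, and all*
$$LR^2\le\rho\le L^m,\qquad2L/\lambda\le\ell\le\lambda^3\rho,$$
*the medium passes, at $(x,e',q')$ and with window $(\rho,\lambda^3\rho)$,*

- *$\mathrm{Slow}(\ell,\tau)$ if $\ell/\tau\ge(1+C\delta)v_L(q,e)$;*
- *$\mathrm{Fast}(\ell,\tau)$ if $\ell/\tau\le(1-C\delta)v_L(q,e)$.*

*Proof.* W.o.p., the medium is $K$-good in $B_{4L^m}$. By a union bound, we may also assume that $\mathcal G$ and the conclusion of Proposition 5.3 hold for all translates of the cell problem by lattice points of $B_{3L^m}$.

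By Lemma 4.4, it suffices to prove
$$\mathrm{Slow}\big((1+\delta)L,\ (1-C\delta)\mathbb E\mathcal T\big)\quad\text{and}\quad\mathrm{Fast}\big((1-\delta)L,\ (1+C\delta)\mathbb E\mathcal T\big)$$
with window $(R,K^2L)$, for $x\in B_{2L^m}$, $|e'-e|\le1/R$ and $|q'/q-1|\le2\delta$.

Translate so that the lattice point nearest to $x$ is the origin. Then $|(y-x)\cdot e'-y\cdot e|\le C$ in $B_R(x)$. We apply Proposition 3.4 with
$$N=\{y\cdot e>-H/4\},\qquad P=CKH,\qquad r=L^{-10},$$
and with $C\delta$ in place of $\delta$. Since $T\le4\Lambda L$ below, we have $R_*\le L^{532}\ll R/H$.

For Slow, let $S$ be a subflow satisfying the hypotheses of the test at $t=0$. Take $S_1=S$ and $S_2=S_\Pi$. The hypotheses of Proposition 3.4 hold for the following reasons.

- In $N_0$, the test gives the slab condition, the pressure bound, and $f_1\le K^2L/R^2\le r^{42}$.
- The two media are the same.
- Near $\partial N$, the pressure of $S$ is at most $(1+C\delta)qH/4$. That of $S_\Pi$ is at least $(1-C\delta)qH/4$, by Lemma 5.1.
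- In $N_0$, the set $S(0)$ lies behind $\{y\cdot e=-L-1\}$.

So if $x\in S(T)$, then $x\in S_\Pi((1+C\delta)T+r)$. Lemma 2.2(a) gives $\mathcal T\le(1+C\delta)T+C$. By Proposition 5.3, this is impossible for $T=(1-C'\delta)\mathbb E\mathcal T$ with $C'$ large.

For Fast, take $S_1=S_\Pi$, $S_2=S$ and $T=\mathcal T+C$, so that $x\in S_\Pi(T)$. The cell source is at most $r^{42}$ in $N$. The other hypotheses follow in the same way from Lemma 5.1 and the hypotheses of the test. Thus $x\in S((1+C\delta)\mathbb E\mathcal T)$. ∎

**Proposition 5.5 (Effective velocity).** *For every $q>0$ and unit vector $e$, the limit $\bar V(-qe)=\lim_{L\to\infty}v_L(q,e)$ exists. If $q\in[1/K,K]$ and $(q',e')$ is close to $(q,e)$, then*
$$|\bar V(-q'e')/v_L(q,e)-1|\le C\delta.\tag{5.4}$$
*The function $\bar V$ has the properties stated in Theorem 1.2.*

*Proof.* Fix $m_1$ with $m_1\kappa\ge4000$, and let $L^{m_1}\le L'\le L^{m_1^2}$. Consider the cell problem at scale $L'$ with parameters $(q',e')$, and mark its quantities with primes.

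Take $x=0$, $\rho=H'/8$ and $\ell=L'$. Then $\lambda^3\rho\ge CK'^3L'$. So on $\mathcal G'$, Lemma 5.1 shows that this cell flow satisfies the hypotheses of both tests in Lemma 5.4 at $t=0$, for every $\tau\le4\Lambda L'$. Therefore, w.o.p.,
$$\mathcal T'=(1+O(\delta))\,L'/v_L(q,e).$$
Since $\mathcal T'\le\Lambda L'$ always, and $v_L\le CK^2$, taking expectations gives
$$|v_{L'}(q',e')/v_L(q,e)-1|\le C\delta.$$

Every $L'\ge L^{m_1}$ is reached by a chain $L=L_0,L_1,\dots$ with $L_j^{m_1}\le L_{j+1}\le L_j^{m_1^2}$. Along it, $\sum_jL_j^{-\kappa/4}\le C\delta$. So the last estimate holds for all $L'\ge L^{m_1}$. This proves that the limit exists, and it gives (5.4). Continuity follows from (5.4).

The cell source is proportional to $q$. Hence a cell flow is a superflow for the cell problem with any smaller $q$, and $v_L$ is nondecreasing in $q$.

Finally, for $q\ge1$ we have $V(y,q\,\cdot)\le\Lambda^2qV(y,\cdot)$. So the cell flow with slope $q$, slowed down by the factor $\Lambda^2q$, is a subflow for slope $1$. Thus $\bar V(-qe)\le\Lambda^2q\bar V(-e)$. Also $\bar V(-e)\le C$, by (5.4) at a fixed scale $L$. ∎

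## 6. The homogenization result

*Proof of Theorem 1.2.* Constants may now depend on $\mathcal O$ and $T$.

*Step 1: the limit flow.* If a subflow of (1.2) lies in $B_{3\varrho}$ with $\varrho\ge1$, its pressure is at most $C\varrho^2$. By Lemma 2.2(b), dry balls of radius $\varrho$ then shrink with speed at most $C\varrho$. So subflows grow at most exponentially, and Lemma 2.3 gives a flow $\bar\Omega$ on $[0,\infty)$.

*Step 2: the event $\Sigma_0$.* Let $m_2=10^6$. For $L=2^j$, choose polynomially many pairs $(q,e)$ so that every $(q',e')$ with $q'\in[1/K,K]$ is close to one of them. By the Borel–Cantelli lemma, there is an event $\Sigma_0$ of probability one on which the following hold:

- for all large $j$, the conclusion of Lemma 5.4, with $m=m_2+1$, holds for all these pairs;
- for all large $j$, the medium is $K$-good in $B_{L^{m_2+1}}$;
- (4.2) holds for all large integers $n$.

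Fix $\omega\in\Sigma_0$.

*Step 3: comparison with the limit.* Rescale space, time and pressure by $1/\varepsilon$. Then (1.1) has data $(A,V,\varepsilon F)$, and (1.2) has data $(\bar A,\bar V,\varepsilon\bar F)$. Choose $L=2^j$ with $L^{m_2}\le1/\varepsilon<(2L)^{m_2}$.

Let $S_1$ be a subflow of one of these problems and $S_2$ a superflow of the other. Suppose that both start from $\mathcal O/\varepsilon$, and that $S_1$ stays in $B_{C/\varepsilon}$. We apply Proposition 4.7 to $S_1$ and $S_2(\Lambda r+\cdot)$, with
$$r=K^{-1/2}/\varepsilon,\qquad\lambda=L^{-602},\qquad Q=CK^{1/2},\qquad\bar f=\varepsilon\bar F,$$
with slab width $C/\varepsilon$, and with the parameter $\delta$ there equal to $0$.

The pressures are at most $C/\varepsilon$. Also $\mu\ge\tau\ge\varepsilon^{-0.9}$, and by (4.2),
$$\mathcal E\le C(K\varepsilon^{-0.2}+\varepsilon^{-2/3})\le\mu.$$
This verifies hypothesis 1.

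The slopes in hypothesis 2 lie in $[cK^{-1/2},CK^{1/2}]\subset[1/K,K]$. At such a slope, both problems pass Slow with speed $(1+C\delta)\bar V(-qe)$ and Fast with speed $(1-C\delta)\bar V(-qe)$, where $\delta=L^{-\kappa/4}$. For (1.1), this follows from Lemma 5.4 and (5.4). For (1.2), it follows from Corollary 2.6 and (5.4). Thus hypothesis 2 holds with $M=1+C\delta$.

We obtain $S_1(t)\subset S_2(Mt+Cr)$. In the original variables, this reads
$$\Omega^1(t)\subset\Omega^2(t+\varepsilon^\alpha)\quad\text{for }t\le T+1\text{ and small }\varepsilon,\tag{6.1}$$
with $\alpha=\kappa_0/(3m_2)$, whenever both sides are defined.

*Step 4: parts 1 and 2.* Choose $\varrho$ with $\bar\Omega(T+2)\subset B_\varrho$. Suppose that a subflow of (1.1) starting from $\mathcal O$ leaves $B_{\varrho+1}$ by time $T+1$. By (2.1), we can stop it after it has left $B_{\varrho+1}$ but while it is still in $B_{\varrho+2}$. Then (6.1) places it in $B_\varrho$, a contradiction. So these subflows are uniformly bounded, and Lemma 2.3 gives $\Omega_\varepsilon$. Corollary 3.5(a) gives its uniqueness.

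Applying (6.1) in both directions proves the inclusions in part 2. These hold for every flow of (1.2) starting from $\mathcal O$, so letting $\varepsilon\to0$ gives uniqueness for (1.2). The Hausdorff bound follows from the inclusions and from (2.1) for $\bar\Omega$.

*Step 5: the pressures.* Fix $0<h<t\le T$. By part 2 and Lemma 2.2(a), for small $\varepsilon$,
$$\bar\Omega(t-h)+B_{ch}\subset\Omega_\varepsilon(t),\qquad\Omega_\varepsilon(t)+B_{ch}\subset\bar\Omega(t+h).$$
Lemma 4.6, with $z=0$ and the parameters of Step 3, gives
$$\zeta_\varepsilon*\bar p(t-h)-o(1)\le p_\varepsilon(t)\le\zeta_\varepsilon*\bar p(t+h)+o(1)$$
uniformly in space. Here $\zeta_\varepsilon$ is a mollifier of radius $\varepsilon\mu\to0$.

Since $\bar p$ is nondecreasing in time, $t\mapsto\bar p(t)\in L^1$ is continuous outside a countable set. At a point of continuity, let $\varepsilon\to0$ and then $h\to0$. This gives $p_\varepsilon(t)\to\bar p(t)$ in $L^1$, and hence in every $L^n$ with $n<\infty$, because the pressures are uniformly bounded.

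A compact set on which the arrival time of $\bar\Omega$ is less than $t$ has a fixed neighborhood that is eventually wet. There the functions $p_\varepsilon(t)$ are uniformly Hölder continuous, by the De Giorgi–Nash theorem. A compact set on which the arrival time exceeds $t$ is eventually dry. In both cases the convergence is uniform. ∎
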